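\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fe}{\mathfrak e}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Div}{div}
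\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Anomalous dissipation with $C^{1,\alpha}$ forces]{Anomalous dissipation for the 3D Navier--Stokes equations\\ with $C^{1,\alpha}$ forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Navier--Stokes equations on the three-dimensional torus exhibit anomalous dissipation, from a fixed smooth initial datum, under body forces that converge in $C([0,1];C^{1,\alpha})$ for some $\alpha>0$. The Euler equations are locally well posed for such forces. The forces can be taken arbitrarily small, and the solutions lose almost all of their energy for every small viscosity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\T=\R/2\pi\Z$. This paper is about the inviscid limit of the forced Navier--Stokes system
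\begin{equation}\label{NS}\tag{NS}
\begin{cases}
\partial_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu+f^\nu&\text{on }\T^3\times[0,1],\\
\Div u^\nu=0,\qquad u^\nu(\cdot,0)=u_0 .
\end{cases}
\end{equation}
All our solutions are smooth. They are therefore unique among Leray solutions, and they satisfy
\begin{equation}\label{energy}
\frac12\|u^\nu(1)\|_{L^2}^2+\nu\int_0^1\|\nabla u^\nu\|_{L^2}^2\,dt=\frac12\|u_0\|_{L^2}^2+\int_0^1\!\!\int_{\T^3}f^\nu\cdot u^\nu\,dx\,dt .
\end{equation}
The \emph{zeroth law of turbulence}, on which Kolmogorov's theory \cite{K41} rests, asserts that the viscous term can survive the limit:
\begin{equation}\label{AD}
\liminf_{\nu\to0}\ \nu\int_0^1\|\nabla u^\nu\|_{L^2}^2\,dt>0 .
\end{equation}
The statement has content only if the small scales are made by the nonlinearity, and not supplied by the datum or the force. One therefore fixes a smooth $u_0$ and asks how regular the forces can be, uniformly in $\nu$.

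Bru\`e and De Lellis \cite{BDL} singled out the Lipschitz class as the dividing line. If the forces are bounded in $C^{1,\alpha}$, the limit is a classical Euler flow for some time, and \eqref{AD} can hold only if this flow blows up. They approached the line from below. Along a sequence of viscosities they obtained \eqref{AD} with forces bounded in $C([0,1];C^\beta)$ for all $\beta<1$. With forces bounded in $C([0,1];W^{1,s})$ for all $s<\infty$, they obtained only a dissipation that tends to zero slowly.

Later work gave examples with Onsager-critical bounds \cite{BCCDS,CP}, with time-independent forces \cite{JS}, with total dissipation \cite{Ch}, and with other geometries \cite{Li}. To our knowledge, in all known examples on $\T^3$ the forces are controlled only in norms below the Lipschitz one. There is a structural reason. The examples are independent of $x_3$, as in \cite{JY}, so that $u_3$ is a passive scalar driven by a planar Navier--Stokes flow. A force bounded in $W^{1,s}$, $s>1$, keeps that flow in the DiPerna--Lions class \cite{DL}, where anomalous dissipation is impossible. Thus the mechanisms known for passive scalars \cite{DEIJ,CCS,AV,BSW,EL,HR,LLT} do not by themselves reach the line.

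On the other side of the line, blow-up for Euler is now known: with $C^{1,\alpha}$ data \cite{El}, with $C^{1,\alpha}$ forces \cite{CMZ}, and very recently with smooth data and smooth or zero force \cite{AB,OA,Zh,ABC}. Blow-up is necessary for \eqref{AD}, but these results do not give it. For instance, the solution of \cite{ABC} is bounded and is singular at one point only, so no energy is lost at the singular time. For \eqref{AD}, a fixed amount of energy has to pass through every scale.

Our main theorem crosses the Lipschitz line.

\begin{theorem}\label{main}
There is $\alpha\in(0,1)$ with the following property. For every $\sigma\in(0,1)$ there are an integer $K_0$, a number $\nu_0>0$ and forces $f^\nu\in C^\infty(\T^3\times[0,1])$, $0<\nu<\nu_0$, such that \eqref{NS} with
\[
u_0(x)=(0,0,\sin K_0x_1)
\]
has a smooth solution $u^\nu$, and:
\begin{itemize}
\item[(i)] $\|f^\nu\|_{C([0,1];C^{1,\alpha}(\T^3))}\le\sigma$, and $f^\nu$ converges in this space as $\nu\to0$;
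\item[(ii)] $\|u^\nu\|_{L^\infty}\le2$ and $\|u^\nu(1)\|_{L^2}\le\sigma$.
\end{itemize}
In particular, by \eqref{energy}, there is an absolute constant $C$ such that
\[
\nu\int_0^1\|\nabla u^\nu\|_{L^2}^2\,dt\ \ge\ \frac12\|u_0\|_{L^2}^2-C\sigma\qquad\text{for every }\nu\in(0,\nu_0).
\]
\end{theorem}

If the forces are not required to be small, the datum can be arbitrary.

\begin{corollary}\label{cor}
For every smooth divergence-free $u_0$, for instance $u_0=0$, there are smooth forces $f^\nu$, converging in $C([0,1];C^{1,\alpha}(\T^3))$ as $\nu\to0$, for which \eqref{NS} has smooth solutions satisfying \eqref{AD}.
\end{corollary}

This strengthens both main theorems of \cite{BDL} and settles the case of $W^{1,s}$ forces left open there. Section~\ref{sec:comments} states what remains open and Section~\ref{sec:strategy} describes the construction. The proof is self-contained and uses none of the blow-up theorems quoted above.

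\section{Further comments}\label{sec:comments}

Let $f$ be the limit of the forces in Theorem~\ref{main}. The proof produces a smooth solution $u$ of the Euler equations with force $f$ on $[0,1)$, and $u^\nu$ coincides with $u$ up to a time that tends to $1$ as $\nu\to0$. All the dissipation therefore concentrates at the first singular time of a classical Euler flow.

Theorem~\ref{main} falls short of the zeroth law for one smooth force in two ways. First, our exponent $\alpha$ is a very small absolute constant. We use the force to absorb localization errors and to make certain small deformations, and both are affordable only for small $\alpha$.

\begin{question}
Can \eqref{AD} hold on $\T^3$, for a fixed smooth datum, with forces bounded in $C^k$ for every $k$?
\end{question}

Second, as in \cite{BDL}, the forces depend on the viscosity. We prescribe the flow and do not prove that it is stable.

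\begin{question}
Can one take $f^\nu$ independent of $\nu$ in Corollary~\ref{cor}?
\end{question}

\section{Strategy of the proof}\label{sec:strategy}

\subsection{The force}
We construct the velocity and read off the force. For a divergence-free field $u$ and any field $F$ put
\[
\cF[u]=\partial_tu+u\cdot\nabla u,\qquad [F]=\sup_t\big(\|\curl F\|_{C^\alpha(\T^3)}+\|F\|_{C^0(\T^3)}\big).
\]
If $\PP$ is the Leray projector, $u$ solves \eqref{NS} with force $\PP\cF[u]-\nu\Delta u$. By the Schauder estimates,
\begin{equation}\label{schauder}
\sup_t\|\PP F\|_{C^{1,\alpha}}\le C[F].
\end{equation}

For most of the time our velocity has the form $(v,\theta)$ and is independent of $x_3$. The scalar $\theta$ carries almost all the energy and is transported by $v$. We want $v$ to mix $\theta$ in finite time. At scale $r$ the force can drive $v$ only with gradients of size $r^\alpha$, which is far too slow.

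\subsection{The cascade}
One step of the cascade starts with $v=0$ and with $\theta$ \emph{layered}: on many small squares it is almost a function of one variable, with frequency about $K$. The step ends in the same situation, at a frequency at least $K^7$. It involves a parameter $\Lambda$, which is a small power of $K$, and has three ingredients.

\emph{Rows of dipoles.} The planar Euler equations have a travelling wave made of a periodic row of vortex dipoles, which needs no force to move fast. Once it has passed, the fluid is again at rest and has undergone a shear. This is the drift of Darwin \cite{Da}. A train of $M$ rows produces a shear of strength $M$. Between two trains the force can afford a weak transversal shear. With $L$ trains we obtain alternating shears, as in \cite{DEIJ,EL,LLT}, and the frequency grows by a factor close to $M^L$. The rows also create exponentially fine filaments along their separatrices. The weak shears are so small that these filaments stay in thin lanes, which we discard.

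\emph{Vibration.} The rows must be created, and this is the only three-dimensional part of the step. We shake the fluid across the layers with an amplitude that depends on $x_3$. This acts on $\theta$ as an oscillating gravity, to which exact layers do not respond. A tiny corrugation of the layers, prepared beforehand by the force, does respond, and at second order it leaves behind a large planar velocity. This is the averaging mechanism of Kapitza's pendulum \cite[\S30]{LL}. Quadratic effects of large-scale oscillations are also used in the control of fluids \cite{AS}. We choose the corrugation so that the resulting velocity is exactly the desired set of rows. Using the large gradients of one scale to amplify a seed at the next is the principle of \cite{CMZ}.

\emph{Closing the loop.} The vibration requires $\theta$ to be layered over $\Lambda^{C}$ wavelengths, and $C$ does not depend on $L$. The gain $M^L$ is an arbitrarily high power of $\Lambda$. For $L$ large, the output of one step therefore meets the requirements of the next.

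For a given viscosity we follow the cascade for finitely many steps and absorb the viscous term in the force. We then perform one last step, with a much larger $L$, in which $\theta$ is allowed to diffuse.

\subsection{Conventions}
In the plane we write $\nabla^\perp=(-\partial_y,\partial_x)$ and $\{f,g\}=f_xg_y-f_yg_x$. The time-one map of a vector field $X$ is $\exp(X)$. We fix an even cutoff $\zeta\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$. We also fix a smooth step $\lambda:\R\to[0,1]$, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$.

The letters $c,C$ denote absolute constants, and $X\lesssim Y$ means $X\le C\Lambda^CY$. We shall choose absolute exponents $c_2\ll c_3\ll A_0$, in this order. The constant hidden in $\lesssim$ does not depend on them. We then fix an integer $q$ and set
\begin{equation}\label{constants}
A=2500A_0,\qquad \delta=\frac1{40q}\le\frac1{16A},\qquad \alpha=\frac{\delta}{1800q}.
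\end{equation}
The frequency $K$ is always large in terms of all these constants. Large numbers are rounded to integers, and lengths are adjusted to make partitions exact, without further mention.

\section{Rows of dipoles and alternating shears}\label{sec:rows}

\subsection{The travelling wave}
We use the variational method of Fraenkel and Berger \cite{FB} and Norbury \cite{No}.

\begin{lemma}\label{wave}
There is $\psi_*\in C^\infty(\R\times\T)$, even in $x$ and odd in $y$, such that $\Delta\psi_*$ is supported in a set $\{|x|\le x_*\}$ and
\[
|\nabla^k\psi_*|\le C_ke^{-|x|},\qquad \{y+\psi_*,\Delta\psi_*\}=0 .
\]
In the strip $0<y<\pi$, the function $\Psi=y+\psi_*$ is harmonic on $\{\Psi>-1\}$. Moreover $\psi_*=-c_*e^{-x}\sin y+O(e^{-2x})$ as $x\to+\infty$, with $c_*>0$.
\end{lemma}

\begin{proof}
Let $\mathsf F$ be smooth and bounded, zero on $(-\infty,0]$ and positive on $(0,\infty)$. Let $\mathsf G$ be its primitive vanishing at $0$. We maximize $\int\mathsf G(\varphi-y-1)$ over $\varphi\in H^1_0(\R\times(0,\pi))$ with $\int|\nabla\varphi|^2\le1$. The supremum is finite by the Poincar\'e inequality. It is positive because admissible functions can be unbounded.

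By Steiner symmetrization we may assume that $\varphi$ is nonnegative, even in $x$ and decreasing in $|x|$. Then $2|x|\varphi(x,y)^2\le\int\varphi(x',y)^2dx'\le\pi$, so $\{\varphi>1\}$ lies in a fixed bounded set. By Rellich's theorem a maximizer exists. It saturates the constraint and solves $-\Delta\varphi=c\,\mathsf F(\varphi-y-1)$ for some $c>0$. Hence it is smooth and positive, and it is harmonic near the walls and for large $|x|$.

Let $\psi_*$ be the odd periodic extension of $-\varphi$. In the strip $\Delta\psi_*=c\,\mathsf F(-\Psi-1)$, which gives the identity for the bracket. The decay and the asymptotics follow from the sine series of $\varphi$, whose first coefficient is positive.
\end{proof}

For every $U$, the stream function $U\psi_*(x-Ut,y)$ thus solves the planar Euler equations. Put $\psi_\Lambda=\zeta(x/\Lambda)\psi_*$. We call \emph{row} the flow with stream function $U\psi_\Lambda(x-x_0-Ut,y)$, where $U>0$.

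\subsection{The drift}
\begin{lemma}\label{drift}
There is a $2\pi$-periodic set $\cZ\supset\pi\Z$, finite modulo $2\pi$, with the following property. Let $Y_\eta=\{y:\dist(y,\cZ)\ge\eta\}$, where $\eta\ge\Lambda^{-1}$ is small. A particle at $(x,y)$ ahead of a row, with $y\in Y_\eta$, is overtaken by the row and comes to rest at $(x+d(y),y)$, where
\begin{equation}\label{dbounds}
|d'|\ge c\eta,\qquad |d^{(k)}|\le C_k\eta^{-k-2}\quad(k\ge0)\qquad\text{on }Y_\eta .
\end{equation}
In the meantime it moves by at most $C\eta^{-2}$ in $x$ and $\pi$ in $y$. Along its trajectory, the differential of the flow between any two times is bounded by $C\eta^{-6}$.
\end{lemma}

\begin{proof}
We may take $U=1$ and $0<y<\pi$. We first treat the wave without truncation. In the moving frame the flow is $\nabla^\perp\Psi$.

The function $\Psi$ is harmonic and not locally constant near $\{0\le\Psi\le\pi\}$, and $\nabla\Psi\to e_2$ at infinity. It therefore has finitely many critical points in this set. Let $\cZ_0$ consist of the corresponding critical values together with $0$ and $\pi$. A Taylor expansion at the critical points gives
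\begin{equation}\label{loj}
|\nabla\Psi|\ge c\dist(\Psi,\cZ_0)\qquad\text{on }\{0\le\Psi\le\pi\}.
\end{equation}

Let $(s_1,s_2)$ be a component of $[0,\pi]\setminus\cZ_0$. For $s\in(s_1,s_2)$, the set $\{\Psi=s\}$ has exactly one branch at each end of the strip, and both are asymptotic to $y=s$. They are joined by a regular curve, symmetric in $x$. These curves foliate a simply connected domain. On it $\Psi=\im W$, where $W$ is a conformal map onto $\R\times(s_1,s_2)$ with $\re W=0$ on $\{x=0\}$. Let $Z(\xi+is)$ be the inverse of $W$. By \eqref{loj} and the decay of $\psi_*$,
\begin{equation}\label{Zbound}
|Z'(\xi+is)-1|\le\frac{Ce^{-|\xi|}}{\dist(s,\cZ_0)} .
\end{equation}

On the level $s$ a particle moves towards decreasing $\xi$, with $dt=|Z'|^2|d\xi|$. Its total displacement in the original frame is
\[
d_*(s)=\int_\R\big(|Z'|^2-\re Z'\big)\,d\xi=\int_\R|Z'-1|^2d\xi+\int_\R\re(Z'-1)\,d\xi .
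\]
The last integral does not depend on $s$, by Cauchy's theorem. Since $\Delta|Z'-1|^2=4|Z''|^2$, we get
\[
d_*''(s)=4\int_\R|Z''|^2d\xi\ge c .
\]
The lower bound is uniform in $s$, because $c_*>0$ implies $|Z''|\ge ce^{-\xi}$ for large $\xi$. So $d_*'$ has at most one zero in $(s_1,s_2)$. We obtain $\cZ$ by adding these zeros to $\cZ_0$ and extending evenly and periodically. The lower bound in \eqref{dbounds} follows for $d_*$. The upper bounds, and the bound on intermediate displacements, follow from \eqref{Zbound} and the Cauchy estimates.

In the coordinates $\big(\int_0^\xi|Z'|^2,s\big)$ the flow is a translation. This change of variables preserves area. By \eqref{Zbound}, its differential and that of its inverse are bounded by $C\eta^{-3}$. This gives the last claim.

The truncation modifies the flow only for $|x|\ge\Lambda/2$. There the streamlines are graphs $y=y(x,s)$, and they contribute $\int(\partial_sy-1)\,dx=O(e^{-\Lambda/2})$ to the drift, together with all derivatives. Since $e^{-\Lambda/2}\ll\eta$, all the bounds persist.
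\end{proof}

\subsection{Alternating shears}
Let $\eta\ge\Lambda^{-1}$ be small, let $1\le L\le\eta^{-1/10}$, and set
\begin{equation}\label{SR}
M=\Lambda^{40},\quad\beta=\eta^{20},\qquad S(x,y)=(x+Md(y),y),\quad R(x,y)=(x,y-\beta\sin x).
\end{equation}
To \emph{transport} a function by a map is to compose it with the inverse map.

\begin{lemma}\label{shears}
Let $g\in C_c^\infty(\R\times Y_{4\eta})$ satisfy
\begin{equation}\label{gbounds}
|g|\le\Lambda^6,\qquad|\partial_xg|\le3,\qquad|\partial_yg|\le\Lambda^8 .
\end{equation}
Let $\Omega$ be the set of points within distance $M^{3/2}$ in $x$ and $\eta$ in $y$ of $\supp g$. Suppose that $\Omega$ is contained in a rectangle $I\times J$. Let $\vartheta_*$ be obtained by transporting $\partial_xg$ successively by $S,R,S,\dots,R,S$, with $L$ copies of $S$. Before each transport we allow a convolution with a nonnegative kernel of mass at most one, supported in the ball of radius $\beta$. Then $\vartheta_*=\partial_yg_*+\cE$, where $g_*$ and $\cE$ are smooth and supported in $\Omega$, and
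\[
|g_*|\le\Lambda^6(M\eta^{23})^{-L},\qquad\|\cE\|_{L^2}\le CL\eta^{1/2}|I\times J|^{1/2}.
\]
\end{lemma}

\begin{proof}
The operations move supports by at most $CLM\eta^{-2}\le M^{3/2}$ in $x$ and $3L\beta\le\eta$ in $y$. So all functions below are supported in $\Omega$. Suppose that $|g|\le\Lambda^6$, $|\partial_xg|\le4$ and $|\partial_yg|\le\Lambda^{23}$. Define
\[
g_1=-\frac{g\circ S^{-1}}{Md'(y)},\qquad g_2=\frac{\omega(x)}{\beta}\,g_1\circ R^{-1},\qquad\omega(x)=\frac{\cos x}{\cos^2x+\eta^2}.
\]
We have $|\omega|\le\eta^{-1}$ and $|\omega'|\le C\eta^{-2}$. The chain rule and \eqref{dbounds} give
\begin{align*}
\partial_yg_1&=(\partial_xg)\circ S^{-1}+O(\Lambda^{-10}),&|\partial_xg_1|&\le\frac C{M\eta},&\|g_1\|_\infty&\le\frac{C\|g\|_\infty}{M\eta},\\
\partial_xg_2&=\omega\cos x\;(\partial_yg_1)\circ R^{-1}+O(\Lambda^{-10}),&|\partial_yg_2|&\le C\eta^{-21},&\|g_2\|_\infty&\le\frac{\|g\|_\infty}{M\eta^{23}} .
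\end{align*}
Moreover $0\le\omega\cos x\le1$ and $\|1-\omega\cos x\|_{L^2(I)}\le C\eta^{1/2}|I|^{1/2}$. Thus $\partial_xg_2$ equals the transport of $\partial_xg$ by $S$ and then $R$, up to an error $C\eta^{1/2}|I\times J|^{1/2}$ in $L^2$.

The function $g_2$ obeys the bounds assumed for $g$, except that $\|\partial_xg\|_\infty$ may have grown by $C\Lambda^{-10}$. Since it starts below $3$, we can iterate $L$ times. The convolutions commute with derivatives and increase none of the norms involved. Errors already made are never amplified in $L^2$.
\end{proof}

\section{Creating a row by vibration}\label{sec:vibration}

\subsection{A class of three-dimensional flows}
Write $z=x_3$. Let $\theta(X)$ be a function of a planar variable $X$. Let $\Phi(t,z,\cdot)$ be area-preserving diffeomorphisms, periodic in $z$. Put $\cD=\partial_t+\theta(X)\partial_z$ and define $u$ by
\begin{equation}\label{ansatz}
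u\big(\Phi(t,z,X),z,t\big)=\big(\cD\Phi(t,z,X),\,\theta(X)\big).
\end{equation}
The trajectories of $u$ are $t\mapsto(\Phi(t,z(t),X),z(t))$ with $z(t)=z_0+t\theta(X)$. The map $(X,z_0)\mapsto(\Phi,z)$ is a composition of two volume-preserving maps, so $\Div u=0$. The vertical acceleration vanishes. Hence $\cF[u]=(\mathcal A,0)$ with $\mathcal A\circ\Phi=\cD^2\Phi$. Pulling back $d(\mathcal A_1dx_1+\mathcal A_2dx_2)$ by $\Phi$, we find
\begin{equation}\label{curl}
\curl\cF[u]=\big(-\partial_3\mathcal A_2,\ \partial_3\mathcal A_1,\ \cC\circ\Phi^{-1}\big),\qquad\cC=\cC[\Phi,\theta]:=\sum_{i=1}^2\{\cD^2\Phi_i,\Phi_i\}.
\end{equation}
We shall rescale the horizontal variables by a tiny factor $r$, leaving $t$ and $z$ unchanged. This multiplies $\mathcal A$ by $r$ and leaves $\cC$ invariant. Only $\cC$ will then need care.

\subsection{The model problem}
We work on $\R\times\T$ with an exactly layered scalar $\Theta(x)$, and assume
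\[
\|\Theta\|_{C^{100}}\le C,\qquad|\Theta'|\ge\Lambda^{-8}\ \text{ on }[-x_*,x_*],\qquad0<U\le\Lambda^{241}.
\]
Let $\eps=\Lambda^{-c_2}$ and $\tau=\eps^5$. The vibration lasts for a time $\tau$, and $s=t/\tau\in[0,1]$ is the fast time. Functions will also depend on a parameter $a\in[0,1]$. We let $\|f\|_k$ be the supremum of $e^{|x|/2}|\partial^\gamma f|$ over all derivatives of order $|\gamma|\le k$ in $(s,z,x,y,a)$.

On functions that are odd in $y$, the operator $\Delta^{-1}$ is convolution with a kernel that is integrable against $e^{|x|/2}$. It is therefore bounded in every norm $\|\cdot\|_k$. Put $H=\Delta^{-1}\Theta'\partial_y^2$, and define the corrugation $\chi_0$ by
\[
\chi_1=-U\,\partial_y^{-2}\Big(\frac{\Delta\psi_*}{\Theta'}\Big),\qquad\chi_0=\partial_y^{-2}\Big(\frac{\Delta\chi_1}{\Theta'}\Big).
\]
Both functions are odd in $y$ and supported in $\{|x|\le x_*\}$, and $\|\chi_0\|_{95}\lesssim1$. We have $H\chi_0=\chi_1$ and
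\begin{equation}\label{H2}
H^2\chi_0=-U\psi_* .
\end{equation}
The corrugated scalar is $\theta_a=\Theta\circ\exp(-\eps^3a\nabla^\perp\chi_0)$.

Fix $\Gamma_1,\Gamma_2\in C_c^\infty((0,1))$ with disjoint supports and $\int(\Gamma_i')^2=1$. Set
\begin{equation}\label{bdef}
\Gamma=\Gamma_1(s)\cos z+\Gamma_2(s)\sin z,\qquad b=\tfrac12\eps^{-4}\big(\Gamma_1'(s)\sin z-\Gamma_2'(s)\cos z\big).
\end{equation}
The function $b$ is the displacement of the vibration. These choices give
\begin{equation}\label{Gamma}
2\tau\,\partial_s\partial_zb=\eps\Gamma_{ss},\qquad\int_0^1\Gamma_{ss}\,ds=0,\qquad\int_0^1\Gamma\,\Gamma_{ss}\,ds=-1\quad\text{for every }z .
\end{equation}
The last identity is the reason why the outcome does not depend on $z$.

\begin{lemma}\label{pulse}
If $c_2$ is large enough, there is a smooth function $\chi(t,z,x,y;a)$, $0\le t\le\tau$, which is odd in $y$, vanishes for $a=0$, and satisfies:
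\begin{itemize}
\item[(a)] $\chi=0$ and $\partial_t\chi=aU\psi_*$ at $t=\tau$;
\item[(b)] $\|\chi\|_{25}\lesssim\eps^4$, and $\|\partial_t\chi|_{t=0}\|_{20}\lesssim\eps$;
\item[(c)] $\big\|\cC[\exp(\nabla^\perp\chi)+be_1,\theta_a]\big\|_{20}\lesssim\eps^2$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The equation.} Write $\chi=\eps^3\xi$ and $\Xi=\exp(\nabla^\perp\chi)$. The function $b$ does not depend on $(x,y)$, and $\tau\cD=\partial_s+\tau\theta_a\partial_z$. By \eqref{Gamma},
\[
\tau^2\cC=\sum_i\big\{(\partial_s+\tau\theta_a\partial_z)^2\Xi_i,\Xi_i\big\}+\big(\eps\Gamma_{ss}+2\tau^2\theta_ab_{zz}\big)\{\theta_a,\Xi_1\}.
\]
With $X=\nabla^\perp\xi$, Taylor's formula gives
\[
\Xi=\id+\eps^3X+\eps^6\int_0^1(1-t')(X\cdot\nabla X)\circ\exp(t'\eps^3X)\,dt' .
\]
In the same way $\theta_a=\Theta+\eps^3a\Theta'\partial_y\chi_0+O(\eps^6)$. Therefore $\{\theta_a,\Xi_1\}=-\eps^3\Theta'\partial_y^2(\xi+a\chi_0)+O(\eps^6)$. Since $\tau=\eps^5$ and $\tau^2b_{zz}=O(\eps^6)$, we obtain
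\begin{equation}\label{modeleq}
\eps^{7}\cC=\Delta\xi_{ss}-\eps\Gamma_{ss}\Theta'\partial_y^2(\xi+a\chi_0)+\eps^3\cN[\xi].
\end{equation}

Every term of $\cN$ contains a factor that involves $\xi$ or $a\chi_0$, and so decays in $x$. The formulas above show that, for $k\le80$ and $\|\xi\|_{k+6},\|\xi'\|_{k+6}\le1$,
\[
\|\cN[\xi]\|_k\lesssim1,\qquad\|\cN[\xi]-\cN[\xi']\|_k\lesssim\|\xi-\xi'\|_{k+6}.
\]
If $\xi$ is odd in $y$, then $\Xi$ commutes with the reflection in $y$. Since $\theta_a$ is even, $\cC$ and $\cN[\xi]$ are then odd.

\emph{The iteration.} Let $\xi^0=0$, and define $\xi^{n+1}$ by integrating backwards from $s=1$:
\[
\xi^{n+1}_{ss}=\eps\Gamma_{ss}H(\xi^n+a\chi_0)-\eps^3\Delta^{-1}\cN[\xi^n],\qquad\xi^{n+1}|_{s=1}=0,\quad\xi^{n+1}_s|_{s=1}=\eps^2aU\psi_* .
\]
Each iteration loses six derivatives and gains a factor $\eps$. If $c_2$ is large, then for $n\le8$
\[
\|\xi^{n+1}\|_{80-6n}\lesssim\eps,\qquad\|\xi^{n+1}-\xi^n\|_{80-6n}\lesssim\eps^{n+1}.
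\]
We take $\xi=\xi^8$. It vanishes for $a=0$. Since $\partial_t\chi=\eps^{-2}\xi_s$, we have (a), and the first half of (b) is also clear. The right side of \eqref{modeleq} equals $\Delta(\xi^8-\xi^9)_{ss}$, which is $\lesssim\eps^9$. This gives (c).

\emph{The initial velocity.} In this paragraph $O(\cdot)$ is meant in the sense of $\lesssim$, in the norm $\|\cdot\|_{25}$. The first two iterates satisfy
\[
\xi^1=\eps a\Gamma H\chi_0+O(\eps^2),\qquad\xi^2_{ss}=\eps a\Gamma_{ss}H\chi_0+\eps^2a\Gamma\Gamma_{ss}H^2\chi_0+O(\eps^3).
\]
We integrate in $s$ and use \eqref{Gamma} and \eqref{H2}:
\[
\xi^2_s|_{s=0}=\eps^2a\big(U\psi_*+H^2\chi_0\big)+O(\eps^3)=O(\eps^3).
\]
Since $\xi^8-\xi^2=O(\eps^3)$, the second half of (b) follows.
\end{proof}

Thus the vibration takes a state that is almost at rest to a row of speed $U$.

\section{One step of the cascade}\label{sec:step}

\subsection{Layered configurations}
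\begin{definition}
Let $\theta\in C^\infty(\T^2)$ with $|\theta|\le1$. Let $G$ be a finite union of closed squares $Q$ with disjoint interiors. Put $P=K^\delta$. We say that $\theta$ is \emph{layered on $G$ at frequency $K$, with defect $\fe$}, if the following hold.
\begin{itemize}
\item[(L1)] The sides of the squares lie in $[P^A/K,2P^A/K]$, and $|\nabla^k\theta|\le K^k$ on $G$ for $1\le k\le100$.
\item[(L2)] For each $Q$ there is a unit vector $e_Q$ such that $|e_Q\cdot\nabla\theta|\le KP^{-A}$ on $Q$.
\item[(L3)] There is a smooth vector field $\mathbf g$, supported in $G$, with $|\mathbf g|\le P/K$ and $\|\theta-\Div\mathbf g\|_{L^2(\T^2)}\le\fe$.
\end{itemize}
\end{definition}

In this section we fix such a configuration, together with parameters $\Lambda,\eta,T,L$ such that
\begin{equation}\label{admissible}
P\le\Lambda\le P^{2500},\qquad\Lambda^{-1}\le\eta\le K^{-2\alpha},\qquad\eta\le T\le1,\qquad1\le L\le\eta^{-1/10}.
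\end{equation}
By \eqref{constants}, $\Lambda^{A_0}\le P^A\le K$. We keep $M,\beta,\eps,\tau$ as above and set
\[
r=\frac1{K\Lambda^4},\qquad\ell=\Lambda^6,\qquad w=M^2,\qquad D=M^6,\qquad\kappa=\Lambda^{-c_3}.
\]

\subsection{Boxes and trains}
In each square $Q$ we measure lengths in units of $r$. We use positively oriented orthonormal coordinates $(x,y)$, with the $y$-axis along $e_Q$. Taking $A_0\ge3c_3$, the side of $Q$ is at least $\kappa^{-3}$ in these units. We fill all but a fraction $C\kappa$ of its interior with disjoint \emph{boxes}. In centred coordinates each box is
\[
B=\{|x|\le\kappa^{-2},\ |y|\le\kappa^{-1}\}.
\]
Let $B_j=(1-j\eta)B$, and let $J_j$ be the projection of $B_j$ on the $y$-axis.

In a box put $\Theta(x)=\theta(x,0)$. By (L1) and (L2) we have $|\nabla^k\theta|\le\Lambda^{-4k}$ and $|\theta-\Theta|\le\kappa^2$. Interpolation gives
\begin{equation}\label{layered}
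\|\theta-\Theta\|_{C^{20}(B)}\le C\kappa .
\end{equation}
Define
\[
\bar\Theta(x)=\frac1\ell\int_0^\ell\Theta(x+s)\,ds,\qquad E=\{x:|\Theta(x)-\bar\Theta(x)|\ge\eta\}.
\]
If $x\in E$, there is $x'\in[x,x+\ell]$ with $|\Theta'(x')|\ge\eta/\ell\ge\Lambda^{-7}$. Since $|\Theta''|\le\Lambda^{-8}$, we have $|\Theta'|\ge\Lambda^{-8}$ on $[x'-x_*,x'+x_*]$. We call such a point $x'$ \emph{steep}.

Divide the $x$-range of $B_2$ into \emph{blocks} of length $D$. Divide each block, from left to right, into $n_*=1/\eta$ equal intervals $I_1,\dots,I_{n_*}$. Let $i_0$ be the first index in $[2,n_*-12]$ such that $|E\cap I_{i_0}|\ge\eta|I_{i_0}|$. If there is none, the block is left idle. Otherwise we make the following choices.

\emph{Trains.} Divide $I_{i_0}$ into intervals of length $w$. Those in which $E$ has density at least $\eta/2$ have total length at least $\eta^2D/2$. Since $L\eta\ll1$, we can select $L$ of them at mutual distance at least $\eta^3D$. In each one we select $M$ points of $E$ at mutual distance at least $3\ell$, and a steep point for each of these. We obtain $L$ \emph{trains}, each consisting of $M$ steep points $x_j$ at mutual distance at least $2\ell$.

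\emph{Weak shears.} Midway between consecutive trains we place a nonnegative bump of integral one and width $\eta^5D$, rescaled from a fixed profile. Let $h(x)$ be the sum of these $L-1$ bumps.

\emph{Speed.} We set $U=(n_*-4-i_0)\eta D/T$. Thus $\eta D/T\le U\le D/T\le\Lambda^{241}$.

\emph{Cells.} We divide $I_{i_0+4}\cup\dots\cup I_{n_*-7}$ into intervals $I$ of length $w$. The rectangles $I\times J_4$ are called \emph{cells}.

Finally we need some cutoffs in each box. Let $a(y)$ be supported in $J_2$ and equal to $1$ on $J_3$. Let $a_1(y)$ be supported in $J_3$ and equal to $1$ on $J_4$. Both take values in $[0,1]$, and their derivatives are $\lesssim\kappa$. Let $V=\nabla^\perp(-y\,\zeta_1(x)\zeta_2(y))$, where $\zeta_1\zeta_2$ is a standard cutoff supported in the interior of $B$ and equal to $1$ on $B_1$. The box is much longer in $x$ than in $y$, so
\begin{equation}\label{V}
V=e_1\ \text{ on }B_1,\qquad|V_1|\lesssim1,\qquad|V_2|+|\nabla^kV|\lesssim\kappa\quad(1\le k\le20).
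\end{equation}

\subsection{The flow}
For each steep point $x_j$ of each train, we apply Section~\ref{sec:vibration} with the speed of its block and the profile $\zeta(x/2\Lambda)\Theta(x_j+x)$. This gives functions $\chi_{0,j}$ and $\chi_j$. In the box we set
\[
\chi_0^B=a(y)\sum_j\chi_{0,j}(x-x_j,y),\qquad\chi^B=\sum_j\zeta\Big(\frac{x-x_j}\Lambda\Big)\chi_j\big(t,z,x-x_j,y;a(y)\big).
\]
The terms of each sum have disjoint supports. Outside the boxes we let $u=(0,0,\theta)$ at all times. Inside a box we define $u$ in four phases. The first three use \eqref{ansatz}.

\emph{Phase 1 (corrugation), $0\le t\le T/2$.} The scalar in \eqref{ansatz} is $\theta$, and $\Phi=\exp(\lambda(2t/T)\eps^3\nabla^\perp\chi_0^B)$. At the end $u=(0,0,\theta^1)$, where $\theta^1=\theta\circ\exp(-\eps^3\nabla^\perp\chi_0^B)$.

\emph{Phase 2 (matching), $T/2\le t\le T_1:=T-\tau$.} The scalar is $\theta^1$, and $\Phi=\exp(\nabla^\perp\tilde\chi)$ with
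\[
\tilde\chi=\lambda\Big(\frac{t-T/2}{T_1-T/2}\Big)\Big(\chi^B|_{t=0}+(t-T_1)\,\partial_t\chi^B|_{t=0}\Big).
\]

\emph{Phase 3 (vibration), $T_1\le t\le T$.} The scalar is $\theta^1$, and $\Phi=\exp(bV)\circ\exp(\nabla^\perp\chi^B)$. Here $b$ and $\chi^B$ are evaluated at time $t-T_1$.

\emph{Phase 4 (stirring), $t=T+t'$ with $0\le t'\le(1+\eta)T$.} We set $u=(v,\theta(t))$, where $\theta(t)$ is transported by $v=\nabla^\perp\psi$ and $\theta(T)=\theta^1$. The stream function $\psi$ is the sum over the blocks of
\begin{equation}\label{stir}
\sum_ja(y)U\,\psi_\Lambda\big(x-x_j-a(y)Ut',\,y\big)+\beta\,\lambda\Big(\frac{t'}{\eta T}\Big)a_1(y)\,Uh(x-Ut')\cos x .
\end{equation}
The terms in \eqref{stir} have disjoint supports. By the choice of $U$, they never leave their block.

The velocity is smooth at $T/2$. It is continuous at $T_1$ by construction, and at $T$ by Lemma~\ref{pulse}(a). We make it smooth at these two times as follows. Let $u^-$ and $u^+$ be the fields before and after a junction $t_0$. Extend $u^+$ smoothly to earlier times, keeping it divergence free and unchanged near the boundary of the box. On $[t_0-\varrho,t_0]$ use the field $u^-+\lambda_\varrho(u^+-u^-)$, where $\lambda_\varrho=\lambda(1+(t-t_0)/\varrho)$. As $\varrho\to0$, its residual is
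\[
\cF[u^-](t_0)+\big(\lambda_\varrho+(t-t_0)\lambda_\varrho'\big)\big(\cF[u^+]-\cF[u^-]\big)(t_0)+O(\varrho)
\]
in every $C^k$ norm. For $\varrho$ small, this changes the bounds below by at most a constant factor.

\begin{lemma}\label{cost}
For suitable $c_2,c_3,A_0$, the field $u$ is smooth and divergence free on $\T^3\times[0,(2+\eta)T]$. In the original variables,
\[
[\cF[u]]\le C\eta,\qquad|u|\le2 .
\]
For $t\le T$ we have $\|u\|_{C^4(G\times\T)}\le K^C$. For $t\ge T$ we have $|v|\le\eta$, $|\nabla v|\le\Lambda^{242}$ and $\|v\|_{C^5}\le K^C$.
\end{lemma}

\begin{proof}
We first show that $\|\cC\|_{C^1}\le\eta^2$ in the variables $(x,y,z)$. In Phase 4, $\cC$ stands for $\partial_t\Delta\psi+\{\psi,\Delta\psi\}$, which is the only nonzero component of $\curl\cF[u]$.

In Phases 1 and 2, the map $\Phi-\id$ and its derivatives of order at most five are $\lesssim\eps$. This follows from Lemma~\ref{pulse}(b) and $T\ge\Lambda^{-1}$. Hence $\|\cC\|_{C^1}\lesssim\eps$.

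For Phase 3, note that $\cC$ is a polynomial in the derivatives of $\Phi$ and $\theta^1$. All the derivatives that occur are $\lesssim\eps^{-C}$. Fix a point $(x_0,y_0)\in B$. On the unit ball around it, we compare $(\Phi,\theta^1)$ in $C^5$ with a model pair.
\begin{itemize}
\item Suppose that $|x_0-x_j|\le\Lambda/3$ for some $j$, and $\dist(y_0,J_2)\le1$. Then $\exp(bV)$ is the translation by $be_1$ near this point. We use the pair of Lemma~\ref{pulse}(c), with the constant parameter $a=a(y_0)$. By \eqref{layered} and the slow variation of $a$, the difference is $\lesssim\kappa\eps^{-C}$.
\item Otherwise $\chi_0^B=0$ on the ball, and $\chi^B$ is $\lesssim e^{-\Lambda/10}\eps^{-C}$ there with its derivatives. We use the pair $(\id+bV_1(x_0,y_0)e_1,\Theta)$. For this pair $\cC=V_1(x_0,y_0)\{\cD^2b,x\}=0$, because $\cD^2b$ does not depend on $y$. By \eqref{layered} and \eqref{V}, the difference is $\lesssim(\kappa+e^{-\Lambda/10})\eps^{-C}$.
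\end{itemize}
In both cases $\|\cC\|_{C^1}\lesssim\eps^2+(\kappa+e^{-\Lambda/10})\eps^{-C}$.

In Phase 4, each term in the sum over $j$ would be an exact solution if $a$ were constant and there were no truncation. Its residual is therefore $\lesssim\kappa+e^{-\Lambda/2}$. In the last term of \eqref{stir} we have $|Uh|\le C\eta^{-6}$. A time derivative costs at most another factor $C\eta^{-6}$, and a space derivative costs a constant. So its residual is at most $C\beta\eta^{-12}$.

We choose $c_2$ large and then $c_3$ large. Then $\|\cC\|_{C^1}\le\eta^2$ in all phases.

We now return to the original variables. The horizontal velocity, $\cF[u]$ and $\partial_3\mathcal A$ are bounded by $r\Lambda^{C'}$, and their gradients by $\Lambda^{C'}$, where $C'$ depends only on $c_2$ and $c_3$. We choose $A_0$ so large that $\Lambda^{C'+1}\le K^{1/4}$. The third component of $\curl\cF[u]$ is bounded by $\eta^2$, and its gradient by $C\eta^2/r$. Since $K\le r^{-1}\le K^2$ and $\eta\le K^{-2\alpha}$, interpolation gives
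\[
[\cF[u]]\le Cr^{-\alpha}\eta^2+Cr^{1-\alpha}\Lambda^{C'}\le C\eta .
\]
The remaining bounds are read off from the definitions, using $U\le\Lambda^{241}$.
\end{proof}

\subsection{The effect on the scalar}
We call \emph{core} of a cell $I\times J_4$ the set of its points such that
\[
\dist(x,\partial I)\ge\eta w,\qquad\dist(y,\partial J_4)\ge10,\qquad y\in Y_{2\eta}.
\]
The following properties of a cell are immediate from \eqref{stir} and Lemma~\ref{drift}.
\begin{itemize}
\item[(C1)] During $[T,2T]$ the cell sees $2L-1$ \emph{passages}, which are alternately a train and a bump of $h$. A train passes in time at most $3w/U$, and a bump in time at most $2\eta^5D/U$. Before, between and after the passages there are \emph{rest periods}, each of length at least $\eta^3D/4U$, in which $v=0$ on the cell. The cell remains at rest during $[2T,(2+\eta)T]$.
\item[(C2)] A particle that is in the core when a train arrives stays in the cell and is moved by $S$. During the passage, the differential of the flow is bounded by $CM\eta^{-15}$ along its trajectory.
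\item[(C3)] A particle that is in the core when a bump arrives stays in the cell and is moved by $R$. During the passage, the differential of the flow is bounded by $2$.
\end{itemize}
For (C2), we compose at most two partial passages of a row with at most $M$ complete ones. For (C3), note that $\lambda=1$ and $a_1=1$ when a bump reaches the cell. The stream function then does not depend on $y$, so $x$ is constant. The total change in $y$ is $\partial_x\int\psi\,dt=-\beta\sin x$.

\begin{lemma}\label{test}
To each cell we can assign a function $g$ satisfying \eqref{gbounds} and supported in
\[
\{\dist(x,\partial I)\ge3\eta w,\quad\dist(y,\partial J_4)\ge20,\quad y\in Y_{4\eta}\},
\]
such that the sum $\vartheta$ of the functions $\partial_xg$ over all cells satisfies
\[
\|\theta^1-\vartheta\|_{L^2(\T^2)}\le\fe+C\eta^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $g_0(x)=-\int_0^\ell(1-s/\ell)\Theta(x+s)\,ds$, so that $g_0'=\Theta-\bar\Theta$ and $|g_0|\le\ell/2$. Put $g=\zeta_I(x)\zeta_J(y)g_0(x)$. Here the cutoffs have the required supports and equal $1$ on all but a fraction $C\eta$ of the cell, and $|\zeta_I'|\le C/(\eta w)$, $|\zeta_J'|\le C/\eta$. Then \eqref{gbounds} holds.

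Let $G_1$ be the union of the sets $B_1$. In each block, the part of $E$ that is not covered by the intervals $I$ has measure at most $C\eta D$, by the minimality of $i_0$. Off $E$ we have $|\Theta-\bar\Theta|<\eta$. With \eqref{layered}, it follows that $|\theta-\vartheta-\bar\Theta|\le C\eta$ on $G_1$, except on a set of measure $C\eta$. Since also $|G\setminus G_1|\le C\eta$,
\[
\|\theta-\vartheta\|_{L^2(G)}\le\|\bar\Theta\|_{L^2(G_1)}+C\eta^{1/2}.
\]

Up to $C\kappa$, the value $\bar\Theta(x)$ is the average of $\theta$ over $[x,x+\ell]\times[y,y+\ell]$. In the original variables this square has side $\Lambda^2/K$. By (L3) and the divergence theorem, the average of $\Div\mathbf g$ over it is at most $4P/\Lambda^2\le4\eta$ in absolute value. Jensen's inequality now gives
\[
\|\bar\Theta\|_{L^2(G_1)}\le\|\theta-\Div\mathbf g\|_{L^2(G)}+C\eta .
\]
Outside $G$, both $\vartheta$ and $\mathbf g$ vanish. Hence $\|\theta-\vartheta\|_{L^2}\le\fe+C\eta^{1/2}$. Finally $|\theta^1-\theta|\lesssim\eps^3$.
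\end{proof}

\subsection{The next configuration}
\begin{proposition}\label{next}
Take $\Lambda=P$, $\eta=T=K^{-2\alpha}$ and $L=6q$. Then $\theta(2T)$ is layered on a set $G'\subset G$ at a frequency $K'\in[K^7,K^8]$, with defect $\fe+CL\eta^{1/2}$. Moreover, $v$ vanishes near $G'$ for $2T\le t\le(2+\eta)T$.
\end{proposition}

\begin{proof}
These parameters satisfy \eqref{admissible}. By \eqref{constants} we have $M^q=K$ and $\eta^{-150L}=P$. Define
\[
\bar M=M\eta^{-103},\qquad\mu=\bar M^q\ge K,\qquad K'=\mu^6/r=K^7P^4\eta^{-103L},\qquad P'=(K')^\delta .
\]
Then $K^7\le K'\le K^8$, and so $P'\ge P^7$ and $(P')^A\le K^{1/2}$.

\emph{Proof of} (L3). Apply Lemma~\ref{shears}, without convolutions, to the function $g$ of each cell. The set $\Omega$ lies in the core. By (C2) and (C3), the flow from time $T$ to time $2T$ transports $\partial_xg$ into $\partial_yg_*+\cE$. Let $\mathbf g'$ be the sum of the fields $rg_*e_Q$. The flow preserves area and the cells are disjoint. Hence Lemma~\ref{test} gives
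\[
\|\theta(2T)-\Div\mathbf g'\|_{L^2}\le\fe+CL\eta^{1/2},\qquad K'|\mathbf g'|\le P^6\eta^{-126L}\le P' .
\]
Fix a grid of squares on $\T^2$ with side in $[(P')^A/K',2(P')^A/K']$. Let $G'$ be the union of the squares that meet $\supp\mathbf g'$. In units of $r$ they have diameter at most $\mu^{-5}$. Each of them lies in the core of a cell, and so do its successive backward images under the passages. In particular $v$ vanishes near $G'$ after time $2T$, by (C1).

\emph{Proof of} (L1). We work in units of $r$. We have $\theta^1=\theta$ on the cells. So on a new square $\theta(2T)=\theta\circ\Pi^{-1}$, where $\Pi=S\circ(R\circ S)^{L-1}$. Suppose that a function has derivatives of order $k$ bounded by $\mathsf b^k$ for $1\le k\le100$, where $\mathsf b\ge1$. By \eqref{dbounds} and the chain rule, its transport by $S$, or by $S\circ R$, has the same property with $\bar M\mathsf b$ in place of $\mathsf b$. Starting from $\mathsf b=1$ we reach $\bar M^L=\mu^6$. This is (L1).

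\emph{Proof of} (L2). Write $\Pi=\Pi_2\circ\Pi_1$ with $\Pi_2=(S\circ R)^q$. The same argument gives
\[
|\nabla(\theta\circ\Pi_1^{-1})|\le\mu^5,\qquad|\nabla^2\Pi_2^{-1}|\le\mu^2
\]
at the relevant points. At the centre of a new square, the matrix $\nabla\Pi_2^{-1}$ has determinant one. So there is a unit vector $e$ with $|\partial_e\Pi_2^{-1}|\le1$ at the centre, and then $|\partial_e\Pi_2^{-1}|\le2$ on the whole square. Therefore $|\partial_e\theta(2T)|\le2\mu^5$. In the original variables this bound is $2K'/\mu\le K'(P')^{-A}$.
\end{proof}

\section{Anomalous dissipation}\label{sec:dissipation}

\subsection{The inviscid cascade}
The function $\sin K_0x_1$ is layered on $G_0=\T^2$ at frequency $K_0$, with defect $0$. Indeed, we can take $e_Q=e_2$ and $\mathbf g=-K_0^{-1}\cos(K_0x_1)e_1$. Let $K_{n+1}=K_n'$ as in Proposition~\ref{next}, and set
\[
P_n=K_n^\delta,\qquad\eta_n=K_n^{-2\alpha},\qquad t_n=1-2\sum_{j\ge n}\eta_j .
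\]
If $K_0$ is large, then $t_0\ge\frac12$ and $1-t_{n+1}\le\eta_n^2$.

We let $u=u_0$ on $[0,t_0]$. At time $t_n$ we start the flow of Section~\ref{sec:step} on $G_n$, with the parameters of Proposition~\ref{next}. Its planar velocity $v_n$ is defined up to time $1$, and after time $t_{n+1}$ it vanishes near $G_{n+1}$. The earlier velocities $v_j$, $j<n$, continue to transport the scalar outside $G_n$, and they vanish near $G_n$. They only rearrange the scalar outside $G_n$, preserving area. So they affect neither the construction inside $G_n$ nor the $L^2$ bounds in Lemma~\ref{test} and Proposition~\ref{next}.

We obtain a smooth field $u$ on $\T^3\times[0,1)$. At time $t_n$ its third component is layered on $G_n$ at frequency $K_n$, with defect
\begin{equation}\label{defects}
\fe_n\le Cq\sum_j\eta_j^{1/2}.
\end{equation}
Moreover $\cF[u]=\sum_nF_n$, where $F_n$ is the residual of step $n$. Each $F_n$ is smooth on $[0,1]$, vanishes before $t_n$, and satisfies $[F_n]\le C\eta_n$. By \eqref{schauder},
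\begin{equation}\label{f}
f:=\sum_n\PP F_n\in C([0,1];C^{1,\alpha}),\qquad\|f\|_{C([0,1];C^{1,\alpha})}\le C\sum_n\eta_n .
\end{equation}

\subsection{The last step}
Let $N_m=P_m^{243}$ and $\nu_0=e^{-N_0}$. Given $\nu<\nu_0$, choose $m\ge1$ with
\[
e^{-N_m}\le\nu<e^{-N_{m-1}} .
\]
We keep the steps $n<m$. At time $t_m$ we start the flow of Section~\ref{sec:step} on $G_m$, now with
\[
L=\lceil N_m\rceil,\qquad\Lambda=\eta^{-1}=L^{10},\qquad T=\tfrac12(1-t_m).
\]
These parameters satisfy \eqref{admissible}, and $\eta\le\eta_m$. We perform no further steps. Call the resulting field $\tilde u$. Its residual is $\sum_{n<m}F_n+\tilde F$, with $[\tilde F]\le C\eta_m$. After the time $t_*=t_m+T$ it has the form $(v,\theta)$, where $v$ now denotes the total planar velocity.

Up to time $t_*$, the scalar is transported by planar velocities with gradient at most $P_{m-1}^{242}$ and $C^5$ norm at most $K_m^C$. The only exceptions are Phases 1--3 inside the boxes, which are covered by Lemma~\ref{cost}. Gronwall's inequality and the bound $K_m\le K_{m-1}^8$ give
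\begin{equation}\label{growth}
\sup_{t\le t_*}\|\tilde u\|_{C^4}+\sup_{t\ge t_*}\|v\|_{C^4}\le\exp(CP_{m-1}^{242})\le\nu^{-1/2}.
\end{equation}

Let $\mathcal S$ be the solution operator, from time $t_*$ to time $1$, of
\[
\partial_t\vartheta+v\cdot\nabla\vartheta=\nu\Delta\vartheta\qquad\text{on }\T^2 .
\]
It is a contraction in $L^2$.

\begin{proposition}\label{dissipation}
We have $\|\mathcal S\theta(t_*)\|_{L^2}\le\fe_m+CL\eta^{1/2}$.
\end{proposition}

\begin{proof}
Let $\vartheta$ be given by Lemma~\ref{test}, so that $\|\theta(t_*)-\vartheta\|_{L^2}\le\fe_m+C\eta^{1/2}$. It suffices to show that $\|\mathcal S\vartheta\|_{L^2}\le CL\eta^{1/2}$. The passages are much shorter than the rest periods. We can therefore compare the evolution with a pulsed diffusion, in the sense of \cite{FI}.

In units of $r$ the viscosity is $\tilde\nu=\nu/r^2$. It satisfies $e^{-L}\le\tilde\nu\le\beta^2\eta^2$, since $\nu<e^{-N_{m-1}}$ and the other parameters are powers of $K_m$. Let $k_t$ be the heat kernel with viscosity $\tilde\nu$, multiplied by $\zeta(|\cdot|/\beta)$. For $0<t\le1$,
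\begin{equation}\label{kernel}
\|\nabla k_t\|_{L^1}\le C(\tilde\nu t)^{-1/2},\qquad\|(\partial_t-\tilde\nu\Delta)k_t\|_{L^1}\le C\tilde\nu\beta^{-2}\le\eta .
\end{equation}

In each cell we define an approximate solution $\tilde\vartheta$, starting from $\partial_xg$. During a rest period it evolves by convolution with $k_t$. During a passage it is transported by $v$. As in Lemma~\ref{shears}, its support lies in the core during the rest periods. By (C2) and (C3) it lies in the cell at all times. Also $|\tilde\vartheta|\le3$.

Let $t_{\rm r}=\eta^3D/4U$, which is a lower bound for the length of the rest periods. When a passage begins, \eqref{kernel} gives $\tilde\nu|\nabla\tilde\vartheta|^2\le C/t_{\rm r}$. By (C1)--(C3),
\begin{equation}\label{passages}
\int_{\rm passages}\tilde\nu\|\nabla\tilde\vartheta\|_{L^\infty}^2\,dt\le\frac{CL}{t_{\rm r}}\Big(M^2\eta^{-30}\,\frac wU+\frac{\eta^5D}U\Big)\le CL\eta^2 .
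\end{equation}

We now sum over the cells, which are disjoint, and return to the original variables. The sum, still denoted $\tilde\vartheta$, solves
\[
\partial_t\tilde\vartheta+v\cdot\nabla\tilde\vartheta-\nu\Delta\tilde\vartheta=-\nu\Div\mathbf h+\cE_0 .
\]
In each cell, $\mathbf h$ equals $\nabla\tilde\vartheta$ during the passages and vanishes otherwise. By \eqref{kernel} we have $|\cE_0|\le3\eta$. The energy estimate and \eqref{passages} give
\[
\|\mathcal S\vartheta-\tilde\vartheta(1)\|_{L^2}^2\le C\nu\int_{t_*}^1\|\mathbf h\|_{L^2}^2\,dt+C\eta^2\le CL\eta^2 .
\]

It remains to estimate $\tilde\vartheta(1)$. By Lemma~\ref{shears}, in each cell
\[
\tilde\vartheta(1)=k_t*(\partial_yg_*+\cE)
\]
for some $t\ge t_{\rm r}\ge\eta^4/4$. The terms $\cE$ contribute at most $CL\eta^{1/2}$ in $L^2(\T^2)$. For the other terms we use \eqref{kernel} and $M\eta^{23}=\Lambda^{17}$:
\[
|k_t*\partial_yg_*|\le C(\tilde\nu t_{\rm r})^{-1/2}\Lambda^{6-17L}\le Ce^{L/2}\Lambda^{8-17L}\le\eta .\qedhere
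\]
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $u^\nu=\tilde u$ on $[0,t_*]$. On $[t_*,1]$ let $u^\nu=(v,\theta^\nu)$, where
\[
\partial_t\theta^\nu+v\cdot\nabla\theta^\nu=\nu\,\lambda\Big(\frac{t-t_*}\varrho\Big)\Delta\theta^\nu,\qquad\theta^\nu(t_*)=\theta(t_*).
\]
The field $u^\nu$ is smooth, and it is bounded by $2$ by the maximum principle. As $\varrho\to0$, the function $\theta^\nu$ converges smoothly to $\theta(t_*)$ on $[t_*,t_*+\varrho]$, and $\theta^\nu(1)\to\mathcal S\theta(t_*)$ in $L^2$. We fix $\varrho$ small, depending on $\nu$.

Then $u^\nu$ solves \eqref{NS} with the smooth force
\[
f^\nu=\sum_{n<m}\PP F_n+\PP\tilde F-\nu\cdot
\begin{cases}
\Delta\tilde u&\text{for }t\le t_*,\\
\big(\Delta v,\ (1-\lambda(\frac{t-t_*}{\varrho}))\Delta\theta^\nu\big)&\text{for }t\ge t_* .
\end{cases}
\]
By \eqref{schauder}, \eqref{f} and \eqref{growth},
\[
\|f^\nu-f\|_{C([0,1];C^{1,\alpha})}\le C\sum_{n\ge m}\eta_n+C\nu^{1/2}.
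\]
The right side tends to $0$ as $\nu\to0$, because then $m\to\infty$. Together with \eqref{f}, this proves (i) for $K_0$ large.

Lemma~\ref{cost} gives $|v|\le\eta_0$. By Proposition~\ref{dissipation} and \eqref{defects},
\[
\|u^\nu(1)\|_{L^2(\T^3)}\le Cq\sum_j\eta_j^{1/2}+CL^{-4}.
\]
This is at most $\sigma$ for $K_0$ large, which proves (ii).\qed

\subsection{Proof of Corollary~\ref{cor}}
Take the solutions of Theorem~\ref{main} with $\sigma$ small, and call their initial datum $\bar u_0$. They are equal to $\bar u_0$ on $[0,\frac12]$. On this interval we replace them by $(1-\lambda(2t))u_0+\lambda(2t)\bar u_0$. The corresponding force is a fixed smooth field plus $\nu$ times another one. The dissipation changes by $O(\nu)$.\qed

\begin{thebibliography}{99}

\bibitem{AS} A. Agrachev and A. Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. 7 (2005), 108--152.

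\bibitem{AB} L. Alp\"oge and T. Buckmaster, \emph{Blowup for the Euler equations with smooth forcing}, manuscript (2026).

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.

\bibitem{AV} S. Armstrong and V. Vicol, \emph{Anomalous diffusion by fractal homogenization}, arXiv:2305.05048.

\bibitem{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis and M. Sorella, \emph{Onsager critical solutions of the forced Navier--Stokes equations}, arXiv:2212.08413.

\bibitem{BDL} E. Bru\`e and C. De Lellis, \emph{Anomalous dissipation for the forced 3D Navier--Stokes equations}, Comm. Math. Phys. 400 (2023), 1507--1533.

\bibitem{BSW} J. Burczak, L. Sz\'ekelyhidi Jr. and B. Wu, \emph{Anomalous dissipation and Euler flows}, arXiv:2310.02934.

\bibitem{Ch} A. Cheskidov, \emph{Dissipation anomaly and anomalous dissipation in incompressible fluid flows}, arXiv:2311.04182.

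\bibitem{CP} A. Cheskidov and Q. Peng, \emph{Anomalous dissipation at Onsager-critical regularity}, arXiv:2512.24568.

\bibitem{CCS} M. Colombo, G. Crippa and M. Sorella, \emph{Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence}, arXiv:2207.06833.

\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}, arXiv:2309.08495.

\bibitem{Da} C. Darwin, \emph{Note on hydrodynamics}, Proc. Cambridge Philos. Soc. 49 (1953), 342--354.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

\bibitem{DEIJ} T. D. Drivas, T. M. Elgindi, G. Iyer and I.-J. Jeong, \emph{Anomalous dissipation in passive scalar transport}, Arch. Ration. Mech. Anal. 243 (2022), 1151--1180.

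\bibitem{El} T. M. Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. 194 (2021), 647--727.

\bibitem{EL} T. M. Elgindi and K. Liss, \emph{Norm growth, non-uniqueness, and anomalous dissipation in passive scalars}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{FI} Y. Feng and G. Iyer, \emph{Dissipation enhancement by mixing}, Nonlinearity 32 (2019), 1810--1851.

\bibitem{FB} L. E. Fraenkel and M. S. Berger, \emph{A global theory of steady vortex rings in an ideal fluid}, Acta Math. 132 (1974), 13--51.

\bibitem{HR} E. Hess-Childs and K. Rowan, \emph{A universal total anomalous dissipator}, arXiv:2501.18526.

\bibitem{JY} I.-J. Jeong and T. Yoneda, \emph{Vortex stretching and enhanced dissipation for the incompressible 3D Navier--Stokes equations}, Math. Ann. 380 (2021), 2041--2072.

\bibitem{JS} C. J. P. Johansson and M. Sorella, \emph{Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field}, preprint (2024).

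\bibitem{K41} A. N. Kolmogorov, \emph{The local structure of turbulence in incompressible viscous fluid for very large Reynolds numbers}, Dokl. Akad. Nauk SSSR 30 (1941), 301--305.

\bibitem{LL} L. D. Landau and E. M. Lifshitz, \emph{Mechanics}, 3rd ed., Pergamon Press, 1976.

\bibitem{Li} C. Li, \emph{An annular spiral construction for anomalous dissipation in the forced Navier--Stokes equations}, arXiv:2611.29458.

\bibitem{LLT} K. L. Liss, K. Luan and C. Tan, \emph{Sharpness of the Osgood threshold for anomalous dissipation and non-uniqueness in passive scalar transport}, arXiv:2611.24784.

\bibitem{No} J. Norbury, \emph{Steady planar vortex pairs in an ideal fluid}, Comm. Pure Appl. Math. 28 (1975), 679--700.

\bibitem{OA} OpenAI, \emph{Finite time blowup for the Euler equation}, preprint (2026).

\bibitem{Zh} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.

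\end{thebibliography}

\end{document}
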